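\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ran}{r_{\mathrm{an}}}
\newcommand{\eps}{\varepsilon}


\title[Elliptic curves of exact analytic rank $2$]{Infinitely many elliptic curves of exact analytic rank $2$ under the Riemann hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Assuming the Riemann hypothesis for the $L$-functions of the curves $y^2=x^3+k$, we prove that infinitely many elliptic curves over $\Q$ have analytic rank exactly $2$.
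\end{abstract}

\maketitle

\section{Introduction}

The analytic rank $\ran(E)$ of an elliptic curve $E/\Q$ is the order of vanishing of $L(E,s)$ at $s=1$. Combined with the Birch--Swinnerton-Dyer conjecture, the heuristic of Park--Poonen--Voight--Wood \cite{PPVW} predicts that each of $0,1,\ldots,20$ is the analytic rank of infinitely many curves. For $0$ and $1$ this follows from non-vanishing theorems for quadratic twists \cite{BFH}, \cite{MM}. No larger value has been shown to occur infinitely often, even on the generalised Riemann hypothesis; see \cite[Question 1]{Nac}.

Here we obtain the value $2$. Let $E_k$ be the curve $y^2=x^3+k$, and let RH denote the statement that for every integer $k\ge1$ the non-trivial zeros of $L(E_k,s)$ have real part $1$.

\begin{theorem}\label{thm:main}
Assume RH. Then infinitely many elliptic curves over $\Q$ have analytic rank exactly $2$.
\end{theorem}

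The theorem is conditional, and we do not know how to remove the hypothesis.\footnote{RH is used only to know that the ordinates in the explicit formula for $L(E_k,s)$ are real. Nothing is assumed about any other $L$-function, and \S\S\ref{sec:family}--\ref{sec:sums} are unconditional.} The closest earlier result is due to Naccarato \cite[Theorem 1]{Nac}: every elliptic curve over $\Q$ has infinitely many quadratic twists of analytic rank $2$ \emph{or} $4$, provided that the $L$-functions of its twists satisfy the Riemann hypothesis.

Curves of analytic rank at least $2$ have long been available in quantity, because a point of infinite order and an even functional equation together force a double zero. This is the method of Gouv\^ea--Mazur \cite{GM}. Conditional upper bounds for average analytic ranks go back to Goldfeld \cite{Gol} and were developed by Brumer \cite{Bru}, Heath-Brown \cite{HB}, Miller \cite{Mil}, Young \cite{You} and Baier--Zhao \cite{BZ}. The difficulty is to make the two bounds meet. Families with a marked point and a known root number are thin, and the thinner the family, the weaker the upper bound. For the Mordell--Weil rank, where descent gives upper bounds curve by curve, Zywina has shown that $2$, $3$ and $4$ each occur infinitely often \cite{Zyw1}, \cite{Zyw2}.

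Like Naccarato, we trap the rank in a thin family between a lower bound forced by the construction and an upper bound on a first moment. Bhargava--Shankar--Siad--Swaminathan \cite{BSSS} use the same principle for $2$-ranks of class groups of cubic fields. Our family consists of the curves $E_k$ with $k=a^3+b^2$, subject to congruence conditions which make $\ran(E_k)$ even and positive when $k$ is squarefree. It is therefore enough to find an average of $\ran$ that is less than $4$. If one can average over primes up to the power $\sigma$ of the conductor, the explicit formula with Fej\'er's kernel gives the bound $1/\sigma+3/2$, which calls for $\sigma>2/5$. We close the gap from both sides.

First, we reach every $\sigma<3/8$, for products of primes as well as for primes. Poisson summation leads to the exponential sum that Young \cite{You} met in the family of all elliptic curves, but now twisted by cubic Gauss sums and cubic residue symbols. We remove the Gauss sums by Cauchy's inequality and estimate what remains by Fourier analysis on the Eisenstein integers.

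Second, we let the test function depend on the curve. This replaces $1/\sigma+3/2$ by
\begin{equation}\label{eq:bound}
\frac1\sigma+\frac32-\frac\sigma2
\end{equation}
as a bound for a certain weighted average of $\ran$. At $\sigma=3/8$ the former is $25/6$, while \eqref{eq:bound} is $191/48<4$. Weighting zeros by the square of a Dirichlet polynomial is an idea of Montgomery--Odlyzko \cite{MO} and Conrey--Ghosh--Gonek \cite{CGG}; compare also Soundararajan's resonators \cite{Sou} and Fazzari's weighted one-level densities \cite{Faz}. What matters here is that our weight is not the product of a function of the curve and a function of the zero. Each term of the Dirichlet polynomial carries its own kernel, whose Fourier support shrinks as the term gets longer, so that no part of the range $\sigma$ has to be set aside for the weight.

The argument finds analytic rank $2$ in a positive proportion of the family.

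\begin{theorem}\label{thm:count}
Assume RH. For all large $X$,
\[
\#\{1\le k\le X \colon k \text{ is squarefree and } \ran(E_k)=2\}\gg X^{5/6}.
\]
\end{theorem}

The curves we produce are pairwise non-isogenous, and each has a rational point of infinite order. We do not determine their Mordell--Weil ranks.

\section{Proofs}

Throughout, $e(t)=e^{2\pi it}$, the letter $p$ denotes a prime, and a bar over an integer denotes its inverse modulo the relevant denominator.

\subsection{The family}\label{sec:family}

Fix a smooth non-zero function $W\ge0$ supported in $[1,2]$ and a positive multiple $q$ of $72$. For large $T$ let
\[
\cF(T)=\{(a,b)\in\Z^2\colon T^2\le a\le 2T^2,\ T^3\le b\le 2T^3,\ (a,b)\equiv(0,1) \bmod q\}.
\]
We write $\Prob$ and $\E$ for probability and expectation on $\cF(T)$, the pair $(a,b)$ having mass proportional to $W(a/T^2)W(b/T^3)$. The sum of these weights is asymptotic to $(\int W)^2\,T^5/q^2$. We always put $k=a^3+b^2$, so that $2T^6\le k\le12T^6$ and $k\equiv1\pmod q$. Limits are taken as $T\to\infty$, and implied constants may depend on $q$ unless we say otherwise.

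\begin{lemma}\label{lem:family}
The family $\cF(T)$ has the following properties.
\begin{enumerate}
\item If $k$ is squarefree, then $\ran(E_k)$ is even and at least $2$.
\item If every prime up to $z$ divides $q$, then $\limsup\Prob(k\text{ is not squarefree})\le C/z$, where $C$ depends only on $W$.
\item Only $O(T^{4+\eps})$ pairs share their value of $k$ with another pair.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For squarefree $k>1$ the group $E_k(\Q)$ is torsion-free \cite[Exercise 10.19]{Sil}. It contains $(-a,b)$, so $L(E_k,1)=0$ by Coates--Wiles \cite{CW}. Since $k$ is a sixth power in $\Q_2$, $\Q_3$ and $\R$, the local root numbers of $E_k$ at $2,3,\infty$ are those of $E_1$. Their product is the global root number of $E_1$, a curve of conductor $36$ and analytic rank $0$, and so equals $1$. At $p\mid k$ the reduction is potentially good and the discriminant has valuation $2$, so the local root number is $\bigl(\frac{-1}{p}\bigr)$ by \cite[Proposition 2]{Roh}. The global root number is thus $\bigl(\frac{-1}{k}\bigr)=1$.

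(2) If $p^2\mid k$ then $p\nmid q$ and $z<p\le4T^3$. Either $p$ divides both $a$ and $b$, or $p\nmid a$ and $b$ lies in one of at most two classes modulo $p^2$ determined by $a$. The number of such pairs is $O(T^5/(qp)^2+T^2)$, with an absolute constant. Summing over $p$ gives $O(T^5/(q^2z)+T^5/\log T)$.

(3) Distinct pairs with $a^3+b^2=a'^3+b'^2$ have $a\ne a'$. Given $a$ and $a'$, the equation $(b-b')(b+b')=a'^3-a^3$ has $O(T^\eps)$ solutions.
\end{proof}

Let $a_p$ be the $p$-th coefficient of $L(E_k,s)$. It vanishes if $p\equiv2\pmod3$ and $p\nmid 6k$. Let $\cP$ be the set of primes $p\equiv1\pmod 3$ not dividing $q$, and for $p\in\cP$ put
\[
B_p=-\sum_{\rho}\ \sum_{t\bmod p}\rho(t^3+3at+2b),
\]
where $\rho$ runs over the two characters of order $3$ modulo $p$. The relation between such sums and $a_p$ is classical; compare \cite{Wri}.

\begin{lemma}\label{lem:Bp}
Let $p\in\cP$. If $p\nmid k$ then $B_p=a_p+2$. If $p\mid k$ and $p\nmid\gcd(a,b)$ then $B_p=2$. In all cases $|B_p|\le2p$.
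\end{lemma}

\begin{proof}
If $p\nmid k$, the plane cubic $z^3=t^3+3at+2b$ is smooth over $\F_p$. It has three points at infinity, hence $p+3-B_p$ points in all. Putting $z=t+u$ gives a quadratic equation for $t$ with discriminant $-3u^4-18au^2+24bu+9a^2$. This quartic has invariants $I=0$ and $J=6^6k$, so the cubic has Jacobian $y^2=x^3-27\cdot6^6k$. As $-27$ is a sixth power in $\F_p$, the Jacobian is $E_k$, and $p+3-B_p=p+1-a_p$.

In the second case $t^3+3at+2b=(t-t_0)^2(t+2t_0)$ with $t_0\ne0$ in $\F_p$, and each inner sum equals $\sum_{t\ne t_0}\rho\bigl((t+2t_0)/(t-t_0)\bigr)=-1$. The last assertion is trivial.
\end{proof}

\subsection{Character sums}\label{sec:sums}

The aim of this subsection is Lemma \ref{lem:level}. We call a quantity \emph{negligible} if it is $O_A(T^{-A})$ for every $A$.

Let $\cO=\Z[\omega]$ with $\omega=e(1/3)$, and let $\Nm$ and $\Tr$ be the norm and trace. The lattice $\cO\subset\mathbb C$ is self-dual for the pairing $[\xi,\alpha]=\Tr(\xi\alpha/\sqrt{-3})$. A function $f$ on $\cO/d\cO$ has Fourier coefficients
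\[
\hat f(\xi)=d^{-2}\sum_{\alpha\bmod d}f(\alpha)e(-[\xi,\alpha]),\qquad \xi\in d^{-1}\cO/\cO .
\]
Writing $\beta'$ for the conjugate of $\beta$, we call $f$ \emph{radial} modulo $d$ if, for every $\beta\in(\cO/d\cO)^\times$, the function $\alpha\mapsto f(\alpha\beta/\beta')$ is $f$ times a constant of absolute value $1$. Multiplicative characters modulo $d$ and functions of $\Nm\alpha\bmod d$ are radial. The property is preserved by products, by complex conjugation, and by passing to a multiple of $d$.

By a \emph{local factor} at $p\ge5$ we mean a function
\begin{equation}\label{eq:local}
f(\alpha)=\frac{\psi(\alpha)}{p}\sum_{h\bmod p^2}e\Bigl(\frac{c\,\overline{\Nm\alpha}\,h^3+xh}{p^2}\Bigr),
\end{equation}
extended by zero to $\alpha$ not prime to $p$. Here $c,x\in\Z$ with $p\nmid c$, and $\psi$ is a primitive character of $(\cO/p\cO)^\times$ which is trivial on $\F_p^\times$. A local factor is radial modulo $p^2$, and its complex conjugate is again a local factor. Its Fourier transform is concentrated on a circle, in the following sense.

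\begin{lemma}\label{lem:local}
A local factor $f$ at $p$ satisfies $|f|\le2$, and there is an integer $u$ such that
\[
|\hat f(j/p^2)|\le 3p^{-3}\gcd(\Nm j-u,\,p^2)\qquad\text{for all } j\in\cO .
\]
\end{lemma}

\begin{proof}
Since $\sqrt{-3}$ is a unit modulo $p$, we may rescale $j$ and use $\Tr(j\alpha)$ in place of $[j,\alpha]$. We then prove the bound with $x^3+27c\,\Nm j$ in place of $\Nm j-u$.

A class of $h$ modulo $p$ contributes zero to \eqref{eq:local} unless $3c\,\overline{\Nm\alpha}\,h^2+x\equiv0\pmod p$. Hence $|f|\le2$. If $p\mid x$, only the class $h\equiv0$ survives, and $f=\psi$. Then $\hat f(j/p^2)$ vanishes unless $p\mid j$, in which case it is $p^{-2}$ times a Gauss sum of absolute value at most $p$. This suffices, because $p^2\mid x^3+27c\,\Nm j$ for such $j$.

If $p\nmid x$, we may restrict $h$ to units and substitute $h\alpha$ for $\alpha$. As $\psi(h)=1$, this gives
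\[
p^5\hat f(j/p^2)=\sum_{\alpha\in(\cO/p^2\cO)^\times}\psi(\alpha)\sum_{h\in(\Z/p^2\Z)^\times}e\Bigl(\frac{h\Phi(\alpha)}{p^2}\Bigr),\qquad \Phi(\alpha)=c\,\overline{\Nm\alpha}+x-\Tr(j\alpha).
\]
We have $\Phi(\alpha(1+p\beta))\equiv\Phi(\alpha)-p\Tr\bigl((c\,\overline{\Nm\alpha}+j\alpha)\beta\bigr)\pmod{p^2}$. So a class of $\alpha$ modulo $p$ contributes zero unless $j\alpha\equiv-s\pmod p$, where $s=c\,\overline{\Nm\alpha}$, and on such a class $\Phi$ is constant modulo $p^2$. The congruence forces $j$ to be a unit and, on taking norms, $s^3\equiv c\,\Nm j\pmod p$. Thus at most three classes contribute. For each of them, lift $s\bmod p$ to a solution of $s^3\equiv c\,\Nm j\pmod{p^2}$. Evaluating at $\alpha=-s/j$ shows that $\Phi\equiv x+3s\pmod{p^2}$ on the class. The class has $p^2$ elements, and the Ramanujan sum over $h$ is at most $\gcd(x+3s,p^2)$ in absolute value. Finally, $x+3s$ divides $x^3+27s^3$, which is congruent to $x^3+27c\,\Nm j$ modulo $p^2$.
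\end{proof}

\begin{lemma}\label{lem:corr}
Fix $C>0$, and let $1\le d,r,P,Q\le T^C$, where $d,r$ are integers and $r$ is squarefree and prime to $6d$. Let $f=f_0\prod_{p\mid r}f_p$, where $f_0$ is radial modulo $d$ with $|f_0|\le1$, and $f_p$ is a local factor at $p$. Let $w\ll1$ be a smooth function on $\mathbb C$, supported in $|z|^2\le4P$, whose partial derivatives of each order $\nu$ are $O_\nu\bigl(T^C(Q/\sqrt P)^\nu\bigr)$. Then
\[
\sum_{\alpha\in\cO}f(\alpha)w(\alpha)\ll T^{\eps}\Bigl(\frac Pr+Q^2d^{3/2}r\Bigr).
\]
\end{lemma}

\begin{proof}
The group $(\cO/d\cO)^\times$ has order $\gg d^{2-\eps}$ and acts on $d^{-1}\cO/\cO$ by $\xi\mapsto\xi\beta/\beta'$, preserving $|\hat f_0|$. Let $\xi$ have additive order $d_0$. If $\beta=v_0+v_1\omega$ fixes $\xi$, then $(\beta-\beta')\xi=v_1\sqrt{-3}\,\xi=0$, so $d_0\mid3v_1$. The stabiliser therefore has order at most $3d^2/d_0$, and the orbit has $\gg d_0d^{-\eps}$ elements. By Parseval's identity, $\hat f_0(\xi)\ll T^\eps d_0^{-1/2}$.

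Now write $\xi\in(dr^2)^{-1}\cO$ as $j/(d_0r^2)$, where $d_0\mid d$ is the order of $r^2\xi$ modulo $\cO$. By the preceding bound, Lemma \ref{lem:local} and the Chinese remainder theorem,
\[
\hat f(\xi)\ll T^{2\eps}d_0^{-1/2}r^{-3}\gcd(\Nm j-u,\,r^2)
\]
for an integer $u$ depending only on $f$ and $d_0$. Poisson summation expresses our sum as $\sum_\xi\hat f(\xi)\hat w(\xi)$, where $\hat w(\xi)$ is a constant multiple of $\int w(z)e([\xi,z])\,dz$. We have $\hat w\ll P$, and integration by parts shows that the terms with $|\xi|>T^\eps Q/\sqrt P$ have negligible sum. The remaining terms have $\Nm j\le V$, where $V=T^{2\eps}Q^2d_0^2r^4/P$. Each value of $\Nm j$ occurs $O(T^\eps)$ times, and
\[
\sum_{0\le v\le V}\gcd(v-u,r^2)\le\sum_{c\mid r^2}c\,(V/c+1)\ll T^\eps(V+r^2).
\]
So each $d_0\mid d$ contributes $\ll T^{O(\eps)}(Q^2d_0^{3/2}r+P/r)$.
\end{proof}

\begin{lemma}\label{lem:level}
Fix $\theta<9/2$, and let $n$ run over squarefree products of primes in $\cP$. Then
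\[
\sum_{1<n\le T^\theta}\frac1n\,\Bigl|\E\prod_{p\mid n}B_p\Bigr|\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
It suffices to save a fixed power of $T$ in each range $P<n\le2P$ with $1\le P\le T^\theta$. Let $\eps>0$ be small in terms of $\theta$, and put
\[
H=PT^{-2},\qquad L=PT^{-3+\eps},\qquad M=27q/4 .
\]
Then
\begin{equation}\label{eq:saving}
L^3/P\le T^{2\theta-9+3\eps}\le1 .
\end{equation}

\smallskip\noindent\emph{Step 1: Poisson summation in $a$ and $b$.}
Up to sign, $\prod_{p\mid n}B_p$ is the sum over the primitive cubic characters $\rho$ modulo $n$ of
\[
F_\rho=\sum_{t\bmod n}\rho(t^3+3at+2b)=\frac1{\tau(\bar\rho)}\sum_{v,t\bmod n}\bar\rho(v)\,e\Bigl(\frac{vt^3+3vta+2vb}{n}\Bigr),
\]
where the Gauss sum $\tau(\bar\rho)$ has absolute value $\sqrt n$. Put $\hat W(y)=\int W(s)e(ys)\,ds$ and apply Poisson summation in $a$ and $b$. The dual variables satisfy $h\equiv3qvt$ and $l\equiv2qv\pmod n$. They determine $v$ and $t$, and $vt^3\equiv h^3\,\overline{Ml^2}\pmod n$. Writing $m=Ml^2$, we find that $\E F_\rho\ll P^{-1/2}|U_\rho|$, where
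\[
U_\rho=\sum_{\gcd(l,n)=1}\bar\rho(l)\,e\Bigl(-\frac{l\bar n}{q}\Bigr)\hat W\Bigl(\frac{lT^3}{qn}\Bigr)\sum_{h\in\Z}\hat W\Bigl(\frac{hT^2}{qn}\Bigr)e\Bigl(\frac{h^3\bar m}{n}\Bigr).
\]
We must therefore bound $P^{-3/2}\sum_n\sum_\rho|U_\rho|$. The term $l=0$ is absent because $n>1$, and the terms with $|l|>L$ have negligible sum. So we may assume that $1\le|l|\le L$.

\smallskip\noindent\emph{Step 2: Poisson summation in $h$.}
As in \cite{You}, we use the reciprocity law $\bar m/n\equiv-\bar n/m+1/(mn)\pmod1$. Poisson summation modulo $m$ then turns the sum over $h$ into $m^{-1}\sum_{x\in\Z}S(x,n)I(x,n)$, where
\[
S(x,n)=\sum_{h\bmod m}e\Bigl(\frac{-\bar nh^3+xh}{m}\Bigr),\qquad
I(x,y)=\int_\R\hat W\Bigl(\frac{sT^2}{qy}\Bigr)e\Bigl(\frac{s^3}{my}-\frac{xs}{m}\Bigr)ds .
\]
Let $P/2\le y\le4P$. Integration by parts gives $I(x,y)\ll_\nu H\bigl((m/H+H^2/P)/|x|\bigr)^\nu$ for every $\nu$. With negligible error we may thus assume that $|x|\le X_0$, where $X_0=PT^{-4+3\eps}$. Since $H^3/(mP)\le(L/l)^2$, differentiation under the integral sign gives
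\begin{equation}\label{eq:deriv}
P^\nu\,\partial_y^\nu I(x,y)\ll_\nu H\,(L/l)^{2\nu}.
\end{equation}
The integral of $e(\lambda s^3+\mu s)$ over any interval is $\ll\min(|\lambda|^{-1/3},|\lambda\mu|^{-1/4})$.\footnote{The first bound is van der Corput's third derivative test, and it implies the second if $|\mu|^3\le|\lambda|$. Otherwise use the first derivative test where $|s|\le\frac13|\mu/\lambda|^{1/2}$ and the second derivative test elsewhere.} As $\hat W$ has bounded variation, it follows that
\begin{equation}\label{eq:airy}
I(x,y)\ll\min\bigl((mP)^{1/3},\ m^{1/2}(P/|x|)^{1/4}\bigr).
\end{equation}

\smallskip\noindent\emph{Step 3: factorisation.}
Write $l=\pm l_0r$ with $l_0>0$, where $r$ is the product of the primes $p\nmid q$ that divide $l$ exactly once. Every prime factor of $l_0$ is repeated or divides $q$, so
\begin{equation}\label{eq:l0}
\sum_{l_0\le L}l_0^{-1/2}\ll T^\eps .
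\end{equation}
Fix the sign, $l_0$, $x$, and a dyadic range $D\le r<2D$ with $l_0D\le L$. Put $m_0=Ml_0^2$.

Each $\rho$ is the cubic residue symbol $(\cdot/\alpha)_3$ for a unique $\alpha\equiv1\pmod3$ of norm $n$. By cubic reciprocity \cite[Chapter 9]{IR}, $\bar\rho(r)=\prod_{p\mid r}\psi_p(\alpha)$, where $\psi_p$ is the complex conjugate of $(\cdot/p)_3$. This character is primitive modulo $p\cO$ and trivial on $\F_p^\times$. Since $m=m_0r^2$, the Chinese remainder theorem gives
\[
\bar\rho(r)S(x,n)=r\,S_0\prod_{p\mid r}f_{r,p}(\alpha),\qquad S_0=\sum_{h\bmod m_0}e\Bigl(\frac{\bar r^{\,2}(-\bar nh^3+xh)}{m_0}\Bigr),
\]
where each $f_{r,p}$ is a local factor at $p$. By \cite[Lemma 4.1 and Theorem 4.2]{Vau}, we have $S_0\ll m_0^{1/2+\eps}\gcd(x,m_0)$, and $S_0\ll m_0^{2/3}$ if $x=0$. Together with \eqref{eq:airy}, this shows that $m^{-1}rS_0I(x,y)\ll T^{O(\eps)}\Theta_x$, where
\[
\Theta_0=P^{1/3},\qquad \Theta_x=\gcd(x,m_0)(P/|x|)^{1/4}\quad(x\ne0).
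\]
For later use we note that
\begin{equation}\label{eq:theta}
\sum_{|x|\le X_0}\Theta_x\ll P^{1/3}+T^\eps P^{1/4}X_0^{3/4}\ll T^{O(\eps)}(P^{1/3}+L).
\end{equation}

After we discard the factor $\bar\rho(\pm l_0)$, the part of $U_\rho$ under consideration is
\begin{equation}\label{eq:piece}
\ll T^{O(\eps)}\Theta_x\Bigl|\sum_r f_r(\alpha)w_r(\Nm\alpha)\Bigr|,\qquad f_r=f_{r,0}\prod_{p\mid r}f_{r,p}.
\end{equation}
Here $f_{r,0}(\alpha)$ is $e(-l\bar n/q)S_0$ at $n=\Nm\alpha$, divided by the above bound for $S_0$ and extended by zero to $\alpha$ not prime to $ql_0$. It is defined for all $\alpha\in\cO$, bounded, and radial modulo $27ql_0^2$. The function $w_r(y)\ll1$ is $\hat W(lT^3/(qy))\,I(x,y)$ divided by the right side of \eqref{eq:airy}.

\smallskip\noindent\emph{Step 4: the mean square.}
Let $\Omega\ge0$ be a smooth function supported in $[1/2,4]$ and equal to $1$ on $[1,2]$, and consider
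\[
\Sigma=\sum_{\alpha\in\cO}\Omega\Bigl(\frac{\Nm\alpha}P\Bigr)\Bigl|\sum_rf_r(\alpha)w_r(\Nm\alpha)\Bigr|^2 .
\]
Expand the square, and take a pair $r_1,r_2$ with greatest common divisor $r_0$. The function $f_{r_1}\overline{f_{r_2}}$ is a product of local factors at the primes dividing $r_1r_2/r_0^2$ and of a function of size $O(T^\eps)$ which is radial modulo $d=27ql_0^2r_0^2$. By \eqref{eq:deriv}, Lemma \ref{lem:corr} applies with $Q=(L/(l_0D))^2$. There are $O(D^2/r_0^2)$ pairs for each $r_0$, so
\[
\Sigma\ll T^{O(\eps)}\sum_{r_0<2D}\frac{D^2}{r_0^2}\Bigl(\frac{Pr_0^2}{D^2}+Q^2l_0^3r_0D^2\Bigr)\ll T^{O(\eps)}\Bigl(PD+\frac{L^4}{l_0}\Bigr)\ll T^{O(\eps)}\frac{PL}{l_0},
\]
where the last step uses \eqref{eq:saving}. By Cauchy's inequality, the sum of \eqref{eq:piece} over the $O(P)$ characters $\rho$ is $\ll T^{O(\eps)}\Theta_xP(L/l_0)^{1/2}$. Summing over $x$, $D$, $l_0$ and the sign by means of \eqref{eq:theta} and \eqref{eq:l0}, we arrive at
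\[
P^{-3/2}\sum_n\sum_\rho|U_\rho|\ll T^{O(\eps)}\bigl((L^3/P)^{1/6}+(L^3/P)^{1/2}\bigr).
\]
By \eqref{eq:saving}, this saves a fixed power of $T$ when $\eps$ is small enough.
\end{proof}

\subsection{Moments of sums over primes}\label{sec:moments}

From now on we assume RH. Put $\cL=12\log T$ and $u_p=(\log p)/\cL$. The conductor $N_k$ of $E_k$ is $O(k^2)$, so
\begin{equation}\label{eq:cond}
0\le(\log N_k)/\cL\le1+o(1).
\end{equation}
A \emph{test function} is a real, even, continuous, piecewise polynomial function $g$ of compact support, and its \emph{width} is the supremum of its support. Its transform $\hat g(y)=\int g(u)e(uy)\,du$ is $O((1+y^2)^{-1})$. Define
\[
Z(g)=\sum_{p\in\cP}\frac{B_p}{p}\,u_p\,g(u_p),\qquad\langle g_1,g_2\rangle=\int_0^\infty u\,g_1(u)g_2(u)\,du .
\]
By Mertens' theorem for progressions, the sum of $u_pg(u_p)/p$ over the primes in either non-zero class modulo $3$ tends to $\frac12\int_0^\infty g$.

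We call a function on $\cF(T)$ \emph{null} if it is bounded uniformly in $T$ and tends to $0$ in probability. For example, $\sum_{p\mid qk}u_p/\sqrt p\ll\cL^{-1/2}$ is null. So is $\sum_{p\mid\gcd(a,b)}u_p$, because $\Prob(p\mid\gcd(a,b))\ll p^{-2}$. By Lemma \ref{lem:Bp}, the primes dividing $qk$ therefore make a null contribution to each of the sums over a single prime below.

\begin{lemma}\label{lem:explicit}
The following hold on $\cF(T)$.
\begin{enumerate}
\item If $c_p\ll1$ does not depend on $(a,b)$, then the sum of $c_pu_p(a_p^2-2p)/p^2$ over the primes $p\in\cP$ with $p\le T^{9/4}$ and $p\nmid k$ is null.
\item If $g$ has width less than $3/8$, and $1+i\gamma$ runs over the non-trivial zeros of $L(E_k,s)$ with multiplicity, then
\[
\sum_\gamma\hat g\Bigl(\frac{\gamma\cL}{2\pi}\Bigr)=g(0)\frac{\log N_k}{\cL}+\frac32\,\hat g(0)-2Z(g)+(\text{a null function}).
\]
\end{enumerate}
\end{lemma}

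\begin{proof}
(1) The sum is bounded by Hasse's inequality. For $p\in\cP$ not dividing $k$ we have $a_p=2\operatorname{Re}(J_p\chi_p(k))$, where $\chi_p$ is a character of order $6$ and $J_p$ is independent of $k$, with $|J_p|=\sqrt p$ \cite[Chapter 18, \S3]{IR}. Thus $a_p^2-2p=2\operatorname{Re}(J_p^2\rho_p(k))$ with $\rho_p=\chi_p^2$ cubic. Weil's bound gives $\bigl|\sum_{b\bmod p}\rho_p(a^3+b^2)e(vb/p)\bigr|\le2\sqrt p$ for all $a$ and $v$. Poisson summation in $b$ then gives
\[
\E\,\rho_p(k)\bar\rho_{p'}(k)\ll(pp')^{-1/2}+(pp')^{1/2}T^{-3}\qquad(p\ne p').
\]
Hence the mean square of our sum is $\ll\cL^{-2}+T^{-3}\bigl(\sum_{p\le T^{9/4}}p^{-1/2}\bigr)^2$, which tends to $0$.

(2) The explicit formula \cite{Mes}, \cite{Bru} states that the left side equals
\[
g(0)\frac{\log N_k}{\cL}-2\sum_p\sum_{\nu\ge1}\frac{c(p^\nu)}{p^\nu}\,u_p\,g(\nu u_p)+O(1/\cL),
\]
where $|c(p^\nu)|\le2p^{\nu/2}$, and where $c(p)=a_p$ and $c(p^2)=a_p^2-2p$ for $p\nmid6k$. The terms with $\nu\ge3$ give $O(1/\cL)$. Up to null functions, the remaining contributions are as follows. The terms with $\nu=1$ give $-2Z(g)+\hat g(0)$, by Lemma \ref{lem:Bp}. Those with $\nu=2$ and $p\equiv2\pmod3$ have $c(p^2)=-2p$ and give $\hat g(0)/2$. Those with $\nu=2$ and $p\in\cP$ have $p\le T^{9/4}$ and are covered by (1).
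\end{proof}

The next lemma is an instance of the mock-Gaussian behaviour found by Hughes--Rudnick \cite{HR}. Let $Z^*(g)$ be jointly Gaussian variables of mean $0$ and covariance $\langle\cdot,\cdot\rangle$.

\begin{lemma}\label{lem:gauss}
Let $g,g_1,\ldots,g_\nu$ be test functions.
\begin{enumerate}
\item If $g$ has width less than $3/8$, then $\limsup\E|Z(g)|^\nu\le C(g,\nu)$, with a constant independent of $q$.
\item If the widths of $g_1,\ldots,g_\nu$ have sum less than $3/8$, then $\E\prod_iZ(g_i)\to\E\prod_iZ^*(g_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the $g_i$ be as in (2), and put $y_{i,p}=B_pu_pg_i(u_p)/p$. For non-empty $A\subseteq\{1,\ldots,\nu\}$ let $Z_A=\sum_{p\in\cP}\prod_{i\in A}y_{i,p}$. Then $Z_{\{i\}}=Z(g_i)$, and $Z_A$ is null if $|A|\ge3$. For $i\ne j$, one of $g_i,g_j$ has width less than $3/16$, so only primes $p\le T^{9/4}$ occur in $Z_{\{i,j\}}$. Since $B_p^2=2p+(a_p^2-2p)+O(\sqrt p)$ for $p\nmid k$, Lemma \ref{lem:explicit}(1) shows that $Z_{\{i,j\}}-\langle g_i,g_j\rangle$ is null.

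M\"obius inversion over the partitions $\pi$ of $\{1,\ldots,\nu\}$ gives
\begin{equation}\label{eq:distinct}
\sum_{p_1,\ldots,p_\nu\text{ distinct}}\ \prod_iy_{i,p_i}=\sum_\pi\prod_{A\in\pi}(-1)^{|A|-1}(|A|-1)!\,Z_A .
\end{equation}
On the left, $p_1\cdots p_\nu\le T^\theta$ for a fixed $\theta<12\cdot\frac38=\frac92$. By Lemma \ref{lem:level}, the mean of \eqref{eq:distinct} tends to $0$.

Suppose that $\nu$ is even, and take every $g_i$ equal to $g_*(u)=\max(0,1-|u|/\eta)^2$, with $\eta=1/(4\nu)$. The right side of \eqref{eq:distinct} is then $Z(g_*)^\nu+O(1+|Z(g_*)|^{\nu-2})$, so $\E Z(g_*)^\nu\ll1$ by H\"older's inequality. With $s=2\pi\eta y$ we have
\[
\hat g_*(y)=\frac{4\eta}{s^2}\Bigl(1-\frac{\sin s}{s}\Bigr)\gg\frac1{1+y^2}.
\]
For $g$ as in (1) it follows that $|\hat g|\ll\hat g_*$ on $\R$. The $\gamma$ are real, so \eqref{eq:cond} and Lemma \ref{lem:explicit}(2), applied to $g$ and to $g_*$, give
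\begin{equation}\label{eq:dominate}
|Z(g)|\le C'(1+|Z(g_*)|)+(\text{a null function}),
\end{equation}
with $C'$ depending only on $g$ and $\nu$. Hence every moment of $Z(g)$ is bounded.

Return to general $g_i$. By H\"older's inequality, any term of \eqref{eq:distinct} containing a null factor has mean $o(1)$. Therefore
\[
\sum_{\mathcal M}(-1)^{|\mathcal M|}\prod_{\{i,j\}\in\mathcal M}\langle g_i,g_j\rangle\ \E\prod_{i\text{ unmatched}}Z(g_i)\longrightarrow0,
\]
where $\mathcal M$ runs over the partial matchings of $\{1,\ldots,\nu\}$. The same expression for $Z^*$ is the mean of a Wick product, which is $0$. Induction on $\nu$ proves (2). In particular $\E Z(g_*)^\nu$ has a limit independent of $q$, and (1) follows from \eqref{eq:dominate}, first for even $\nu$ and hence for all $\nu$.
\end{proof}

\subsection{The weighted average}\label{sec:weight}

We can now prove the bound \eqref{eq:bound}.

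\begin{lemma}\label{lem:weight}
Let $0<\sigma<3/8$ and $\eps>0$. There are functions $Y\ge0$ on $\cF(T)$, and positive constants $C_1,C_2$ independent of $q$, such that $\E Y\to C_1$, $\limsup\E Y^2\le C_2$, and
\[
\limsup\frac{\E[\ran(E_k)\,Y]}{\E Y}\le\frac1\sigma+\frac32-\frac\sigma2+\eps .
\]
\end{lemma}

\begin{proof}
Let $K$ be a large integer and put $\delta=\sigma/(2K)$. For $1\le j\le K$ choose a test function $g_j$ supported in $(j-1)\delta\le|u|\le j\delta$ such that
\[
\langle g_j,g_j\rangle=1,\qquad \mu_j:=\int_0^\infty u\,g_j(u)\,du\ge\delta\sqrt{j-1}.
\]
This is possible because the normalised indicator function, which can be approximated by trapezoids, gives $\mu_j=\delta\sqrt{j-1/2}$. Put $c_j=\sigma/\sqrt j$, and define polynomials $R_i$ in variables $\xi_1,\ldots,\xi_K$ by
\begin{equation}\label{eq:gen}
\sum_{i\ge0}R_iz^i=\exp\sum_{j=1}^K\Bigl(c_j\xi_jz^j-\frac12c_j^2z^{2j}\Bigr).
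\end{equation}
Every monomial $\xi_{j_1}\cdots\xi_{j_s}$ of $R_i$ has $j_1+\cdots+j_s\le i$. Moreover $\partial R_i/\partial\xi_j=c_jR_{i-j}$, where $R_i=0$ for $i<0$.

Substitute $\xi_j=Z(g_j)$, put $t_i=(K-i)\delta$, and define
\[
G(y)=\sum_{0\le i<K}R_i\,\frac{\sin(2\pi t_iy)}{\pi y},\qquad Y=G(0)^2 .
\]
Then $G$ is real, and $G^2=\sum_{i,i'}R_iR_{i'}\,\hat g_{i,i'}$, where $g_{i,i'}$ is the convolution of the indicator functions of $[-t_i,t_i]$ and $[-t_{i'},t_{i'}]$. This is a test function of width $\sigma-(i+i')\delta$. By RH,
\[
\ran(E_k)\,Y\le\sum_\gamma G\Bigl(\frac{\gamma\cL}{2\pi}\Bigr)^2 .
\]
Apply Lemma \ref{lem:explicit}(2) to each $g_{i,i'}$, multiply by $R_iR_{i'}$, and sum. The null functions contribute $o(1)$ to the mean, by Lemma \ref{lem:gauss}(1). The coefficient of $(\log N_k)/\cL$ is $\int G^2\ge0$, so \eqref{eq:cond} gives
\begin{equation}\label{eq:main}
\E[\ran(E_k)Y]\le\E\!\int_\R G^2+\frac32\,\E Y-2\sum_{i,i'}\E\bigl[R_iR_{i'}Z(g_{i,i'})\bigr]+o(1).
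\end{equation}
In every monomial on the right the widths have sum at most $\sigma$. By Lemma \ref{lem:gauss}(2), we may compute the limit with $Z^*$ in place of $Z$.

The $\xi_j$ are then independent standard Gaussians. The product of the series \eqref{eq:gen} at $z$ and at $z'$ has mean $\exp\sum_jc_j^2(zz')^j$. Hence the $R_i$ are orthogonal, and for $i\le K$ the number $h_i=\E R_i^2$ is the coefficient of $z^i$ in $(1-z)^{-\sigma^2}$. Put
\[
V_1=\sum_{0\le i<K}h_it_i,\qquad V_2=\sum_{0\le i<K}h_it_i^2 .
\]
We obtain $\E\int G^2\to2V_1$ and $\E Y\to4V_2$.

For the remaining term of \eqref{eq:main}, Gaussian integration by parts gives
\[
\E\bigl[R_iR_{i'}Z^*(g_{i,i'})\bigr]=\sum_j\langle g_j,g_{i,i'}\rangle\,c_j\,\E\bigl[R_{i-j}R_{i'}+R_iR_{i'-j}\bigr].
\]
Only $j=|i-i'|$ contributes. The function $g_{i,i+j}$ equals $2t_{i+j}$ on $|u|\le j\delta$, so $\langle g_j,g_{i,i+j}\rangle=2t_{i+j}\mu_j$. We also have $c_j\mu_j\ge\sigma\delta(1-1/j)$ and $\delta\sum_{1\le j<K-i}t_{i+j}=t_i(t_i-\delta)/2$. Thus the sum over $i,i'$ in \eqref{eq:main} tends to
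\[
4\sum_{0\le i<K}h_i\sum_{1\le j<K-i}c_j\mu_jt_{i+j}\ \ge\ 2\sigma V_2-O(V_1\,\delta\log K),
\]
with an absolute implied constant. Dividing \eqref{eq:main} by $\E Y$, we get
\[
\limsup\frac{\E[\ran(E_k)Y]}{\E Y}\le\frac{V_1}{2V_2}\bigl(1+O(\delta\log K)\bigr)+\frac32-\sigma .
\]
Now $h_i\sim i^{\sigma^2-1}/\Gamma(\sigma^2)$ and $t_i=\frac\sigma2(1-i/K)$. So, as $K\to\infty$,
\[
\frac{V_1}{2V_2}\longrightarrow\frac1\sigma\cdot\frac{\int_0^1s^{\sigma^2-1}(1-s)\,ds}{\int_0^1s^{\sigma^2-1}(1-s)^2\,ds}=\frac{2+\sigma^2}{2\sigma}=\frac1\sigma+\frac\sigma2 .
\]
This gives the required inequality once $K$ is large in terms of $\sigma$ and $\eps$. We take $C_1=4V_2$, and Lemma \ref{lem:gauss}(1) with H\"older's inequality supplies $C_2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:count}]
Take $\sigma=0.374$, for which \eqref{eq:bound} is less than $3.987$. Lemma \ref{lem:weight} provides $Y$ with $\E[\ran(E_k)Y]\le3.99\,\E Y$ for all large $T$. Let $\mathcal A$ be the event that $\ran(E_k)<4$. Then
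\[
4\,\E Y-4\,\E[Y\mathbf 1_{\mathcal A}]\le\E[\ran(E_k)Y],
\]
so $\E[Y\mathbf 1_{\mathcal A}]\ge\E Y/400$. By Cauchy's inequality,
\[
\liminf\Prob(\mathcal A)\ge c_0:=C_1^2/(400^2C_2).
\]
Since $c_0$ does not depend on $q$, Lemma \ref{lem:family}(2) allows us to fix $q$ so that $k$ fails to be squarefree with probability at most $c_0/2$ for large $T$. By Lemma \ref{lem:family}(1), every pair in $\mathcal A$ with $k$ squarefree has $\ran(E_k)=2$. There are therefore $\gg T^5$ such pairs, and by Lemma \ref{lem:family}(3) they give $\gg T^5$ distinct values $k\le12T^6$. Taking $T=(X/12)^{1/6}$ proves Theorem \ref{thm:count}.

For these $k$, the primes $p\ge5$ of bad reduction for $E_k$ are exactly the prime factors of $k$. The curves are thus pairwise non-isogenous, and Theorem \ref{thm:main} follows.
\end{proof}

There is little room in the argument. The quantity \eqref{eq:bound} is less than $4$ only for $\sigma>(\sqrt{33}-5)/2=0.3722\ldots$, and Lemma \ref{lem:level} requires $\sigma<0.375$.

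\end{document}
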